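\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}

\begin{document}

\title{Catalysis, Marginal Reducibility and Bound Entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a quantum state can be converted into another by local
operations and classical communication with a correlated catalyst if and
only if it is asymptotically reducible to it in the marginals. This
equivalence was known for distillable states. We establish it for all
finite dimensional states and any number of parties, and we allow
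catalysts that are infinite dimensional and have infinite entanglement.
It follows that correlated catalysis changes neither the distillable
entanglement nor the distillable key of any bipartite state. In
particular, no bound entangled state can be distilled catalytically,
whether or not its partial transpose is positive. We also show that the
distillable entanglement is unchanged by the use of several finite
dimensional catalysts that may become correlated with each other.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares two ways of enlarging the class of state
transformations that distant parties can perform by local operations and
classical communication (LOCC). One is to borrow an entangled state,
called a catalyst, and to return it afterwards. The other is to process
many copies of the input together. Our main goal is to show that the two
have the same power for every input state, when the catalyst may become
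correlated with the output and the copies are judged one at a time. This
is done in Section \ref{s_equiv}.

Catalysts were introduced by Jonathan and Plenio \cite{jp}. Kondra, Datta
and Streltsov \cite{kds} proved that, once correlations are allowed, the
catalytic transformations between bipartite pure states are exactly the
asymptotic ones. There is a general construction, going back to
\cite{dfly} and \cite{ss}, that turns a protocol for many copies into a
catalytic one. The difficulty lies in the converse. A catalyst can be
used again and again, but the parties must first obtain it. Ganardi,
Kondra and Streltsov \cite{gks} proved the converse for distillable
states, by preparing the catalyst from distilled Bell pairs. This left
open the case of undistillable inputs, from which most catalysts cannot
be prepared even approximately, however many copies are available.

In Section \ref{s_memory} we show that the catalyst does not have to be
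prepared. The parties run the protocol with a faithful product state in
its place, measure the first outputs, and select on the results. The
state that they obtain may be far from the catalyst, but it gives almost
the same output at every later step. The underlying fact is the merging
of opinions of Blackwell and Dubins \cite{bd}, which was used by van
Handel \cite{vh} to prove the stability of quantum filters. Our
observation is that the filter can be realized by LOCC from copies of the
input, and that it can then take the place of the catalyst.

We next turn to distillation. Recall that an entangled state is called
bound entangled if no Bell pairs can be distilled from it. Lami, Regula
and Streltsov \cite{lrs} proved that catalysts cannot be used to distill
a state with positive partial transpose, and it was shown in \cite{gks}
that they do not increase the distillable entanglement of a distillable
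state. These two cases are not exhaustive, since Faisal \cite{fa} has
recently found bound entangled states whose partial transpose is not
positive. In Section \ref{s_dist} we prove that catalysts leave the
distillable entanglement of every state unchanged. We prove the same for
the distillable key. For the key, even the undistillable states include
both states of positive rate \cite{hhho} and entangled states of rate
zero (see \cite{bhptw}).

In the last section we consider several catalysts, each of which is
returned only as a marginal. Here we adapt the relative entropy argument
of Piani \cite{pi} and of \cite{lrs}. This shows that the distillable
entanglement is again unchanged, and that no key can be obtained from a
state of key rate zero. It does not give the full equivalence for several
catalysts, which we leave as a question.

\section{Preliminaries}\label{s_prel}

Here we fix our notation and recall the two kinds of transformation that
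we shall compare.

Let $p\geq 2$ be the number of parties. A {\bf system} is a tensor
product $S=S_1\otimes\cdots\otimes S_p$ of separable Hilbert spaces, the
$j$-th of which is held by the $j$-th party. We write $ST$ for the tensor
product of two systems, formed party by party, and $S^n$ for the product
of $n$ copies of $S$. A {\bf state} is a positive operator of trace one,
and a {\bf channel} is a completely positive, trace preserving map on the
trace class operators. The trace norm is denoted by $\|\cdot\|_1$, and
all distances between states are measured in this norm. If $\omega$ is a
state on $T^m$, then $\omega_i$ denotes its marginal on the $i$-th copy
of $T$.

An {\bf LOCC protocol} has finitely many rounds. In each round one party
applies an instrument with at most countably many outcomes to its own
space and announces the outcome. The instrument may depend on the earlier
announcements, and it may change the local space. Summing over all
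outcomes gives an {\bf LOCC channel}. These channels are closed under
composition, tensor products and finite convex combinations. They include
the preparation of a product state and the discarding of a system.

Throughout the paper, $\rho$ and $\sigma$ are states on finite
dimensional systems $S$ and $T$. The system $C$ that carries the catalyst
may be infinite dimensional, except in Section \ref{s_marg}.

\begin{defn}\label{d_cat}
We write $\rho\to_c\sigma$ if there exist a system $C$, a state $\tau$ on
$C$ and an LOCC channel $\Lambda$ from $SC$ to $TC$ such that
\[
\Tr_C\Lambda(\rho\otimes\tau)=\sigma
\quad\text{and}\quad
\Tr_T\Lambda(\rho\otimes\tau)=\tau .
\]
We call $\tau$ the {\bf catalyst}. We say that $\rho$ is
{\bf catalytically convertible} to $\sigma$ if $\sigma$ is a limit of
states $\sigma'$ with $\rho\to_c\sigma'$.
\end{defn}

Thus the catalyst is returned exactly, but it may depend on $\sigma'$. No
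bound is placed on its entropy or its entanglement.

\begin{defn}\label{d_red}
We say that $\rho$ is {\bf reducible to $\sigma$ in the marginals} if for
every $\epsilon>0$ there exist positive integers $m$ and $n$ with
$m\geq(1-\epsilon)n$ and an LOCC channel $\Gamma$ from $S^n$ to $T^m$
such that
\[
\|\Gamma(\rho^{\otimes n})_i-\sigma\|_1\leq\epsilon,
\qquad i=1,\dots,m.
\]
\end{defn}

These are the notions studied in \cite{gks}. Asymptotic transformations
with an error condition on the marginals were also considered in
\cite{fltp}.

For a system $C$, let $\cl K_C(\rho)$ be the closure of the set of all
states $\Gamma(\rho^{\otimes n})$, where $n\in\bb N$ and $\Gamma$ is an
LOCC channel from $S^n$ to $C$. This set is convex. It also contains the
states that can only be prepared with some positive probability.

\begin{lemma}\label{l_repeat}
Suppose that an LOCC protocol with output system $C$ is applied to
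$\rho^{\otimes n}$, and that some event determined by the announcements
has probability $q>0$. Then the output state $\kappa$ conditioned on this
event belongs to $\cl K_C(\rho)$.
\end{lemma}
\begin{proof}
Run the protocol $l$ times independently. Keep the output of the first
run in which the event occurs, or that of the last run if it never
occurs. The resulting state is within $2(1-q)^l$ of $\kappa$.
\end{proof}

Finally, we fix a measurement on $T$. For each party, choose finitely
many positive operators that sum to the identity and span $\cl B(T_j)$.
Let $\{E_a\}_{a\in A}$ be the family of their tensor products. This
measurement can be performed by LOCC, and the operators $E_a$ span
$\cl B(T)$. Hence the linear map
\[
\mu:\cl B(T)\to\ell^1(A),\qquad \mu(X)=(\Tr E_aX)_{a\in A},
\]
is injective, and there is a constant $c_T$ such that
\begin{equation}\label{eq_tom}
\|X\|_1\leq c_T\|\mu(X)\|_1,\qquad X\in\cl B(T).
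\end{equation}

\section{Protocols with Memory}\label{s_memory}

A catalyst that is used repeatedly acts as a memory, which is passed from
each step of a protocol to the next. In this section we show that the
initial entanglement of such a memory can be dispensed with. We do not
assume that the memory is restored, or that the steps are all the same.

\begin{defn}
A {\bf protocol with memory} consists of a system $C$ and a sequence
$(\Lambda_i)_{i\geq1}$ of LOCC channels from $SC$ to $TC$. Given the
input state $\rho$, we set
\[
\Phi_i(\xi)=\Tr_T\Lambda_i(\rho\otimes\xi),\qquad
\Psi_i(\xi)=\Tr_C\Lambda_i(\rho\otimes\xi).
\]
The {\bf outputs} of the protocol with initial state $\tau$ are the
states
\[
\sigma_i(\tau)=\Psi_i\Phi_{i-1}\cdots\Phi_1(\tau),\qquad i\geq1 .
\]
\end{defn}

Fix such a protocol. Measuring the $i$-th output splits $\Phi_i$ into the
completely positive maps
\[
\Phi_{i,a}(\xi)=\Tr_T\big[(E_a\otimes I)\Lambda_i(\rho\otimes\xi)\big],
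\qquad a\in A,
\]
which satisfy
\begin{equation}\label{eq_split}
\sum_{a\in A}\Phi_{i,a}=\Phi_i
\quad\text{and}\quad
\Tr\Phi_{i,a}(\xi)=\Tr E_a\Psi_i(\xi).
\end{equation}
For a word $w=(a_1,\dots,a_n)\in A^n$ and a state $\xi$ on $C$, let
\[
\Phi_w=\Phi_{n,a_n}\cdots\Phi_{1,a_1},\qquad
P_\xi(w)=\Tr\Phi_w(\xi).
\]
Since each $\Phi_i$ preserves the trace, these numbers are the
probabilities of the cylinder sets for a probability measure on
$A^{\bb N}$. We denote this measure by $P_\xi$ as well.

Each local space of $C$ is separable, and so carries a faithful state.
Let $\pi$ be the tensor product of such states. Then $\pi$ is faithful,
and it can be prepared by local operations. We have
$P_\xi(w)=\Tr\big(\xi\,\Phi_w^*(I)\big)$ with $\Phi_w^*(I)\geq0$.
Therefore $P_\pi(w)=0$ implies that $P_\xi(w)=0$ for every $\xi$. Define
\[
h_n^\xi(w)=\frac{P_\xi(w)}{P_\pi(w)},\qquad w\in A^n,
\]
with the convention that $0/0=0$. We regard $h_n^\xi$ as a function of
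the first $n$ letters of any longer word or infinite sequence.

The following lemma is the form of the theorem of Blackwell and Dubins
\cite{bd} that we need; compare \cite{vh}.

\begin{lemma}\label{l_merge}
For every state $\tau$ on $C$, the sequence $(h_n^\tau)_{n\geq1}$ is
Cauchy in $L^1(P_\pi)$.
\end{lemma}
\begin{proof}
For any state $\xi$, the identity $\sum_aP_\xi(wa)=P_\xi(w)$ shows that
$(h_n^\xi)$ is a martingale with respect to $P_\pi$. If $\xi\leq c\pi$
for some constant $c$, then $0\leq h_n^\xi\leq c$. In this case the
martingale converges in $L^1(P_\pi)$.

Such states $\xi$ are dense in the set of all states. Indeed, let $Q_l$
be the spectral projection of $\pi$ for the interval $[1/l,1]$. Then
$Q_l\leq l\pi$, and $Q_l$ increases strongly to $I$ because $\pi$ is
faithful. The normalizations of $Q_l\tau Q_l$ are therefore dominated by
multiples of $\pi$, and they converge to $\tau$ in trace norm.

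Finally, the positive operators $\Phi_w^*(I)$, $w\in A^n$, sum to $I$.
Hence, for every $n$,
\[
\|h_n^\tau-h_n^\xi\|_{L^1(P_\pi)}
=\sum_{w\in A^n}|P_\tau(w)-P_\xi(w)|\leq\|\tau-\xi\|_1 .
\]
Thus $(h_n^\tau)$ is a uniform limit of Cauchy sequences, and so it is
Cauchy.
\end{proof}

\begin{thm}\label{th_memory}
Let $(\Lambda_i)_{i\geq1}$ be a protocol with memory $C$, let $\tau$ be a
state on $C$ and let $\epsilon>0$. Then there exist $n\in\bb N$ and
$\kappa\in\cl K_C(\rho)$ such that
\[
\|\Psi_i\Phi_{i-1}\cdots\Phi_{n+1}(\kappa)-\sigma_i(\tau)\|_1\leq\epsilon
\quad\text{for every } i>n.
\]
\end{thm}
\begin{proof}
Write $h_i=h_i^\tau$. By Lemma \ref{l_merge}, we may choose $n$ so that
$\|h_i-h_n\|_{L^1(P_\pi)}\leq\epsilon/c_T$ for all $i>n$.

For $w\in A^n$ with $P_\pi(w)>0$, let $\pi_w=\Phi_w(\pi)/P_\pi(w)$.
Suppose that the parties prepare $\pi$, perform the first $n$ steps with
$n$ copies of $\rho$, and measure the $n$ outputs. They see the word $w$
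with probability $P_\pi(w)$, and in that case the memory is in the state
$\pi_w$. By Lemma \ref{l_repeat}, $\pi_w\in\cl K_C(\rho)$. Set
\[
\kappa=\sum_{w\in A^n}h_n(w)\Phi_w(\pi)
=\sum_{w\in A^n,\ P_\pi(w)>0}P_\tau(w)\,\pi_w .
\]
This is a convex combination of the states $\pi_w$, and hence
$\kappa\in\cl K_C(\rho)$.

Now fix $i>n$ and let
$\sigma_i'=\Psi_i\Phi_{i-1}\cdots\Phi_{n+1}(\kappa)$. Expanding each
$\Phi_j$ by means of (\ref{eq_split}), we obtain, for every $a\in A$,
\begin{align*}
\Tr E_a\sigma_i'&=\sum_{v\in A^i,\ v_i=a}h_n(v)P_\pi(v),\\
\Tr E_a\sigma_i(\tau)&=\sum_{v\in A^i,\ v_i=a}P_\tau(v)
=\sum_{v\in A^i,\ v_i=a}h_i(v)P_\pi(v).
\end{align*}
Consequently,
\[
\|\mu(\sigma_i'-\sigma_i(\tau))\|_1
\leq\|h_n-h_i\|_{L^1(P_\pi)}\leq\epsilon/c_T,
\]
and the conclusion follows from (\ref{eq_tom}).
\end{proof}

\begin{remark}{\rm
Only the first $n$ outputs are measured in this construction. The later
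measurements appear in the proof solely through the identity
(\ref{eq_split}), and the later outputs remain available as quantum
states. Note also that $\kappa$ need not be close to the true state of
the memory. For example, if $\rho$ is separable and the memory holds a
Bell pair that is never touched, then the Bell pair is present at all
times, while $\kappa$ is separable.}
\end{remark}

\section{Catalysis and Reducibility in the Marginals}\label{s_equiv}

We can now prove our main result. For distillable bipartite states and
finite dimensional catalysts, the equivalence of (2) and (4) is the
theorem of Ganardi, Kondra and Streltsov \cite{gks}. The implication
(4)$\Rightarrow$(1) is the construction of \cite{dfly,ss}, as adapted in
\cite{kds,gks}; we repeat it in order to identify the catalyst.

\begin{thm}\label{th_main}
Let $\rho$ and $\sigma$ be states on finite dimensional systems shared by
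any number of parties. The following are equivalent:
\begin{enumerate}
\item $\rho$ is catalytically convertible to $\sigma$ by means of finite
dimensional catalysts, each of which is the image of a tensor power of
$\rho$ under an LOCC channel;

\item $\rho$ is catalytically convertible to $\sigma$;

\item for every $\epsilon>0$ there exist a protocol with memory and an
initial state $\tau$ such that $\|\sigma_i(\tau)-\sigma\|_1\leq\epsilon$
for all $i$;

\item $\rho$ is reducible to $\sigma$ in the marginals.
\end{enumerate}
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2) is clear.

\smallskip

(2)$\Rightarrow$(3). Choose $\sigma'$ within $\epsilon$ of $\sigma$ with
$\rho\to_c\sigma'$. Let $\Lambda$ and $\tau$ be as in Definition
\ref{d_cat}, and take $\Lambda_i=\Lambda$ for all $i$. Then
$\Phi_i(\tau)=\tau$, and so every output is equal to $\sigma'$.

\smallskip

(3)$\Rightarrow$(4). Given $\epsilon>0$, take a protocol and an initial
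state as in (3), and let $n$ and $\kappa$ be given by Theorem
\ref{th_memory}. Since $\kappa\in\cl K_C(\rho)$, there exist $l\in\bb N$
and an LOCC channel $\Gamma_0$ with
$\|\Gamma_0(\rho^{\otimes l})-\kappa\|_1\leq\epsilon$.

Let $m\in\bb N$ and start from $l+m$ copies of $\rho$. Use $l$ of them to
put the memory in the state $\Gamma_0(\rho^{\otimes l})$. Then apply
$\Lambda_{n+1},\dots,\Lambda_{n+m}$ in turn, each with a new copy of
$\rho$, and discard the memory. This is an LOCC channel from $S^{l+m}$ to
$T^m$. The $j$-th marginal of its output is
\[
\Psi_{n+j}\Phi_{n+j-1}\cdots\Phi_{n+1}
\big(\Gamma_0(\rho^{\otimes l})\big).
\]
Channels do not increase distances, so this state is within $2\epsilon$
of $\sigma_{n+j}(\tau)$, and hence within $3\epsilon$ of $\sigma$. Since
$l$ does not depend on $m$, the ratio $m/(l+m)$ can be made arbitrarily
close to $1$.

\smallskip

(4)$\Rightarrow$(1). Let $\epsilon$, $m$, $n$ and $\Gamma$ be as in
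Definition \ref{d_red}. Discard outputs if $m>n$, and add outputs in a
product state if $m<n$. We obtain an LOCC channel $\Gamma'$ from $S^n$ to
$T^n$ such that $\omega=\Gamma'(\rho^{\otimes n})$ satisfies
\[
\|\sigma'-\sigma\|_1\leq3\epsilon,\quad\text{where }
\sigma'=\frac1n\sum_{i=1}^n\omega_i .
\]
Let $\omega_{[k]}$ denote the marginal of $\omega$ on the first $k$
copies of $T$. Give the $j$-th party the space
\[
C_j=\bigoplus_{k=1}^nS_j^{\otimes(k-1)}\otimes T_j^{\otimes(n-k)}.
\]
Let $\tau^{(k)}=\rho^{\otimes(k-1)}\otimes\omega_{[n-k]}$, placed in the
$k$-th summand of every party, and let $\tau=\frac1n\sum_k\tau^{(k)}$.
This state can be prepared by LOCC from $2n-1$ copies of $\rho$.

To define $\Lambda$, the parties first measure their indices $k$. (On
$\tau$ these always agree; if they do not, the parties prepare a fixed
product state.) If $k<n$, they store the input and release the last
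stored copy of $T$ as the output. If $k=n$, they apply $\Gamma'$ to the
input together with the $n-1$ stored copies of $S$, and release the last
copy of $T$. In the first case the output is $\omega_{n-k}$ and the
catalyst is left in the state $\tau^{(k+1)}$. In the second case the
output is $\omega_n$ and the catalyst is left in the state $\tau^{(1)}$.
Averaging over $k$, we see that the marginals of
$\Lambda(\rho\otimes\tau)$ are $\sigma'$ and $\tau$.
\end{proof}

Keeping just one of the outputs in condition (4), we obtain the following
consequence.

\begin{cor}\label{c_closure}
If $\rho^{\otimes n}$ is catalytically convertible to $\sigma$ for some
$n$, then $\sigma\in\cl K_T(\rho)$.
\end{cor}

The theorem also applies to rates other than one. Let
$R(\rho,\sigma)=\lim_{\epsilon\to0}\sup m/n$, where the supremum is over
all $m$ and $n$ for which some LOCC channel takes $\rho^{\otimes n}$ to a
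state $\omega$ on $T^m$ with $\|\omega_i-\sigma\|_1\leq\epsilon$ for all
$i$. Define $R^c(\rho,\sigma)$ in the same way, requiring only that
$\rho^{\otimes n}\to_c\omega$.

\begin{cor}
For all $\rho$ and $\sigma$, we have $R^c(\rho,\sigma)=R(\rho,\sigma)$.
\end{cor}
\begin{proof}
Clearly $R\leq R^c$. Suppose that $\rho^{\otimes n}\to_c\omega$, with
$\omega$ as above, and let $0<\delta\leq\epsilon$. By Theorem
\ref{th_main}, for some $N$ an LOCC channel takes $nN$ copies of $\rho$
to at least $(1-\delta)N$ copies of the system $T^m$, each with marginal
within $\delta$ of $\omega$. This gives at least $(1-\delta)Nm$ copies of
$T$, each with marginal within $2\epsilon$ of $\sigma$. Now let
$\delta\to0$ and then $\epsilon\to0$.
\end{proof}

\section{Distillable Entanglement and Distillable Key}\label{s_dist}

In this section there are two parties. Let $\beta_k$ be the maximally
entangled state on $\bb C^{2^k}\otimes\bb C^{2^k}$, that is, the state of
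$k$ Bell pairs. A {\bf private state} of size $k$ is a state of the form
\[
U(\beta_k\otimes\xi)U^*,\qquad
U=\sum_{i,j}|ij\rangle\langle ij|\otimes U_{ij},
\]
where $\xi$ is a state on a finite dimensional system, called the shield,
and the $U_{ij}$ are unitaries on the shield \cite{hhho}.

We treat the distillable entanglement $E_D$ and the distillable key $K_D$
together, and write $X$ for either of them. A {\bf target} of size $k$ is
the state $\beta_k$ if $X=E_D$, and is any private state of size $k$ if
$X=K_D$. Then $X(\rho)$ is the supremum of the numbers
$\liminf_nk_n/n$, taken over all sequences of LOCC channels $\Gamma_n$
and targets $\gamma_n$ of size $k_n$ such that
$\|\Gamma_n(\rho^{\otimes n})-\gamma_n\|_1\to0$. It was shown in
\cite{hhho} that $K_D$, so defined, is the optimal rate of secret key
against an eavesdropper who holds a purification and hears the
communication.

The following properties are well known. We give the arguments, since it
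matters that the estimate in (3) is independent of the shield.

\begin{lemma}\label{l_rates}
Let $X$ be $E_D$ or $K_D$.
\begin{enumerate}
\item $X(\Gamma(\rho^{\otimes n}))\leq nX(\rho)$ for every LOCC channel
$\Gamma$ with finite dimensional output.

\item $X(\omega)\geq\sum_{i=1}^mX(\omega_i)$ for every state $\omega$ on
$T^m$.

\item There is a function $\eta$, with $\eta(\epsilon)\to0$ as
$\epsilon\to0$, such that $X(\sigma)\geq(1-\eta(\epsilon))k$ whenever
$\sigma$ is within $\epsilon$ of a target of size $k\geq1$.

\item If $X(\rho)=0$, then $X(\sigma)=0$ for every
$\sigma\in\cl K_T(\rho)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows by applying $\Gamma$ to blocks of $n$ copies before
distilling.

(2) Given $\omega^{\otimes n}$, apply a distillation protocol for
$\omega_i$ to the $n$ copies of the $i$-th factor, for each $i$. As
$n\to\infty$, the $i$-th marginal of the result is within $o(1)$ of a
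target $U_i(\beta_{k_i}\otimes\xi_i)U_i^*$, where the shield is trivial
if $X=E_D$. Conjugate the joint output by $U^*$, where
$U=\bigotimes_iU_i$. Each of the commuting projections $\beta_{k_i}$ now
has expectation $1-o(1)$, and hence so does their product $\beta_k$,
where $k=\sum_ik_i$. The conjugated state is therefore within $o(1)$ of a
state $\beta_k\otimes\xi$. Thus the joint output is within $o(1)$ of
$U(\beta_k\otimes\xi)U^*$, which is a target of size $k$.

(3) We may assume that $\epsilon\leq1/16$. By the Alicki--Fannes
inequality \cite{af}, moving a state by at most $\delta\leq1/2$ changes
the conditional entropy of a register of dimension $2^k$ by at most
$4\delta k+2h(\delta)$. Here $h$ is the binary entropy, and the bound
does not depend on the conditioning system.

For $E_D$, the claim now follows from the hashing inequality
$E_D\geq-H(T_1|T_2)$ of Devetak and Winter \cite{dw}, whose right hand
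side is equal to $k$ at $\beta_k$. For $K_D$, choose purifications of
$\sigma$ and of the target at distance at most $2\sqrt\epsilon$, with
purifying system $E$. Measure the two key registers, with results $Y$ and
$Z$. By \cite{dw}, $K_D(\sigma)\geq H(Y|E)-H(Y|Z)$. This difference is
equal to $k$ for the target, and we apply the Alicki--Fannes inequality
to both terms.

(4) Fix $\epsilon>0$ with $\eta(\epsilon)<1$. If $X(\sigma)>0$, then some
state $\Gamma(\sigma^{\otimes l})$, with $\Gamma$ an LOCC channel, is
within $\epsilon/2$ of a target of size at least one. By (1) and (3),
$X(\sigma')>0$ for every $\sigma'$ within $\epsilon/(2l)$ of $\sigma$. If
$\sigma\in\cl K_T(\rho)$, then one such $\sigma'$ is the image of a
tensor power of $\rho$ under an LOCC channel, and (1) gives $X(\rho)>0$.
\end{proof}

The {\bf catalytic rate} is defined by
\[
X^c(\rho)=\lim_{\epsilon\to0}\ \sup\frac kn ,
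\]
where the supremum is over all $n\geq1$ and $k\geq0$ such that
$\rho^{\otimes n}\to_c\sigma$ for some $\sigma$ within $\epsilon$ of a
target of size $k$. The catalyst and the shield may depend on $n$, $k$
and $\epsilon$.

\begin{thm}\label{th_dist}
For every bipartite state $\rho$, we have
\[
E_D^c(\rho)=E_D(\rho)\quad\text{and}\quad K_D^c(\rho)=K_D(\rho).
\]
\end{thm}
\begin{proof}
Using a trivial catalyst, we see that $X\leq X^c$. For the converse, let
$\epsilon$ be so small that $\eta(2\epsilon)<1$. Suppose that
$\rho^{\otimes n}\to_c\sigma$, where $\sigma$ is within $\epsilon$ of a
target of size $k\geq1$. By Theorem \ref{th_main}, $\rho^{\otimes n}$ is
reducible to $\sigma$ in the marginals. Thus, for $0<\delta\leq\epsilon$,
some LOCC channel takes $\rho^{\otimes nN}$ to a state $\omega$ with
$m\geq(1-\delta)N$ marginals, each within $2\epsilon$ of the target.
Parts (1), (2) and (3) of Lemma \ref{l_rates} give
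\[
nNX(\rho)\geq X(\omega)\geq\sum_{i=1}^mX(\omega_i)
\geq(1-\delta)N(1-\eta(2\epsilon))k .
\]
Letting $\delta\to0$, we find that
$k/n\leq X(\rho)/(1-\eta(2\epsilon))$. Taking the supremum and letting
$\epsilon\to0$ yields $X^c(\rho)\leq X(\rho)$.
\end{proof}

When the rate is zero, we can say more. The next statement follows from
Corollary \ref{c_closure} and Lemma \ref{l_rates}(4).

\begin{cor}\label{c_bound}
Suppose that some tensor power of $\rho$ is catalytically convertible to
$\sigma$. If $E_D(\rho)=0$, then $E_D(\sigma)=0$. If $K_D(\rho)=0$, then
$K_D(\sigma)=0$.
\end{cor}

Every entangled state of two qubits is distillable \cite{hhh}. Thus no
catalyst can turn copies of a bound entangled state into an entangled
state of two qubits. This removes the hypothesis of a positive partial
transpose from the impossibility result of \cite{lrs} for LOCC.

\section{Marginal Catalysts}\label{s_marg}

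A more permissive kind of catalysis uses several catalysts, which are
independent at the start and may be correlated with each other at the
end. It was introduced in thermodynamics by Lostaglio, M\"uller and
Pastena \cite{lmp}. Takagi and Shiraishi \cite{ts} showed that it removes
all restrictions on state transformations in the resource theory of
coherence. We shall see that nothing of the kind happens for
entanglement. In this section all systems are finite dimensional.

\begin{defn}
We write $\rho\to_m\sigma$ if there exist states $\tau_1,\dots,\tau_r$ on
systems $C^{(1)},\dots,C^{(r)}$ and an LOCC channel $\Lambda$ from $SC$
to $TC$, where $C=C^{(1)}\cdots C^{(r)}$, such that
$\Lambda(\rho\otimes\tau_1\otimes\cdots\otimes\tau_r)$ has marginal
$\sigma$ on $T$ and marginal $\tau_i$ on $C^{(i)}$ for each $i$.
\end{defn}

We set $\tau=\tau_1\otimes\cdots\otimes\tau_r$. By adding a trivial
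catalyst, we may assume that $r\geq2$. The state $\tau$ is not restored,
so $\Lambda$ cannot simply be repeated, and Theorem \ref{th_memory} does
not apply. However, catalysts from independent runs can be regrouped and
used again. This observation comes from \cite{ts}.

\begin{lemma}\label{l_regroup}
Suppose that $\rho\to_m\sigma$. Let $t\geq1$ and $M=r^{t-1}$. Then there
is an LOCC channel that takes $\rho^{\otimes tM}\otimes\tau^{\otimes M}$
to a state on $T^{tM}C^M$ whose marginal on each copy of $T$ is $\sigma$
and whose marginal on each copy of $C^{(i)}$ is $\tau_i$.
\end{lemma}
\begin{proof}
For $t=1$, take $\Lambda$. Given the channel for $t$, perform $r$
independent runs of it, indexed by $\bb Z/r\bb Z$. For each
$j\in\bb Z/r\bb Z$ and $1\leq l\leq M$, form a group that consists of the
$l$-th copy of $C^{(i)}$ from run $j+i$, for $i=1,\dots,r$. These $rM$
groups partition the catalyst systems. The members of a group come from
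different runs, and so their joint state is $\tau$. Apply $\Lambda$ to
each group, with a new copy of $\rho$. All the marginals are then as
required. The number of inputs, and of outputs, is $rtM+rM=(t+1)r^t$.
\end{proof}

The proof of the first part of the next theorem follows Piani's argument
\cite{pi}, as used in \cite{lrs}. The set $\cl K_T(\rho)$ takes the place
of the separable states, or of the states with positive partial
transpose.

\begin{thm}\label{th_marg}
Suppose that $\rho\to_m\sigma$.
\begin{enumerate}
\item We have $\sigma\in\cl K_T(\rho)$.

\item If there are two parties and $E_D(\rho)>0$, then $\rho$ is
reducible to $\sigma$ in the marginals.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $d=\dim C$ and $\pi=I/d$, so that $\pi$ is a product state and
$\tau\leq d\pi$. Fix $t$, and let $M=r^{t-1}$ and $N=tM$. Apply the
channel of Lemma \ref{l_regroup} and measure all $N$ copies of $T$. Let
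$P$ and $Q$ be the resulting distributions on $A^N$ for the inputs
$\rho^{\otimes N}\otimes\tau^{\otimes M}$ and
$\rho^{\otimes N}\otimes\pi^{\otimes M}$, respectively. Then
$P\leq d^MQ$. By the chain rule for the relative entropy $D$, taken with
natural logarithms,
\begin{equation}\label{eq_chain}
M\ln d\geq D(P\|Q)=\sum_{i=1}^N\ \sum_{w\in A^{i-1}}
P(w)\,D\big(P(\cdot|w)\,\|\,Q(\cdot|w)\big).
\end{equation}
Here $P(\cdot|w)$ and $Q(\cdot|w)$ are the conditional distributions of
the $i$-th letter, and words with $P(w)=0$ are omitted.

For each remaining word $w$ we have $Q(w)>0$ and
$Q(\cdot|w)=\mu(\kappa_w)$, where $\kappa_w$ is the conditional state of
the $i$-th output in the second experiment. That experiment uses only
LOCC and copies of $\rho$. By Lemma \ref{l_repeat} and convexity, the
state
\[
\kappa^{(i)}=\sum_{w\in A^{i-1}}P(w)\kappa_w
\]
belongs to $\cl K_T(\rho)$. On the other hand,
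$\sum_wP(w)P(\cdot|w)=\mu(\sigma)$. Since $D$ is jointly convex,
(\ref{eq_chain}) gives
\[
M\ln d\geq\sum_{i=1}^ND\big(\mu(\sigma)\,\|\,\mu(\kappa^{(i)})\big).
\]
One of the terms on the right is therefore at most $(\ln d)/t$. For this
$i$, Pinsker's inequality and (\ref{eq_tom}) yield
\[
\|\sigma-\kappa^{(i)}\|_1\leq c_T\sqrt{2(\ln d)/t}.
\]
As $t$ is arbitrary and $\cl K_T(\rho)$ is closed, (1) follows.

\smallskip

(2) By distillation and teleportation, there is an integer $c$ such that
$\tau^{\otimes M}$ can be prepared by LOCC from $cM$ copies of $\rho$,
with an error that tends to zero as $M\to\infty$. Take $M=r^{t-1}$ and
apply Lemma \ref{l_regroup}. From $(t+c)M$ copies of $\rho$ we obtain
$tM$ outputs, whose marginals are uniformly close to $\sigma$ when $t$ is
large. Since $t/(t+c)\to1$, the proof is complete.
\end{proof}

For two parties, define $E_D^m$ and $K_D^m$ in the same way as the
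catalytic rates, with $\to_m$ in place of $\to_c$.

\begin{cor}
For every bipartite state $\rho$, we have $E_D^m(\rho)=E_D(\rho)$. If
$K_D(\rho)=0$ or $E_D(\rho)>0$, then also $K_D^m(\rho)=K_D(\rho)$.
\end{cor}
\begin{proof}
If $E_D(\rho)>0$, then the proof of Theorem \ref{th_dist} applies to both
rates, with Theorem \ref{th_marg}(2) in place of Theorem \ref{th_main}.
Suppose instead that $X(\rho)=0$ and that $\rho^{\otimes n}\to_m\sigma$.
By Theorem \ref{th_marg}(1) and Lemma \ref{l_rates}(4), $X(\sigma)=0$. By
Lemma \ref{l_rates}(3), when $\eta(\epsilon)<1$ the state $\sigma$ is not
within $\epsilon$ of any target of positive size. Hence $X^m(\rho)=0$.
\end{proof}

We have not been able to remove the hypothesis of distillability from
Theorem \ref{th_marg}(2).

\begin{question}
Does $\rho\to_m\sigma$ always imply that $\rho$ is reducible to $\sigma$
in the marginals?
\end{question}

A positive answer would allow marginal catalysis to be added to the list
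in Theorem \ref{th_main}. It would also give $K_D^m(\rho)=K_D(\rho)$ in
the one remaining case, $0=E_D(\rho)<K_D(\rho)$.

\end{document}
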